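\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Harnack inequalities for time changes]{Harnack inequalities for multiparameter time changes of symmetric Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_1,\dots,L_k$ be commuting symmetric Markov generators on a metric measure space, and suppose that their sum generates a diffusion satisfying the parabolic Harnack inequality. We prove the scale invariant Harnack inequality for the non-divergence operator $\partial_t-\sum_i a_i(t,x)L_i$, where the coefficients are only measurable and bounded between two positive constants. No curvature condition or differentiable structure is assumed, and the ellipticity ratio is arbitrary. The result contains the Krylov--Safonov theorem. It also covers equations on products of fractals and manifolds, and equations that mix divergence and non-divergence structure. On product spaces we obtain the Krylov--Safonov hitting estimate and H\"older continuity also when some of the factors are jump processes, for instance subordinate Brownian motions of different orders.
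\end{abstract}

\subjclass[2020]{Primary 60J45, 35B65; Secondary 60J35, 60J60, 28A80}
\keywords{Harnack inequality, Krylov--Safonov estimate, time change, commuting semigroups, measurable coefficients, fractal, subordinate Brownian motion}

\maketitle

\section*{Introduction}

Take independent symmetric Markov processes $X^1,\dots,X^k$ with generators $L_1,\dots,L_k$, and give each of them its own clock:
\[
Y_t=\bigl(X^1(S^1_t),\dots,X^k(S^k_t)\bigr).
\]
In subordination the clock is independent of the process that it drives. Here the clocks may observe the process. We only ask that their speeds $a_i=dS^i_t/dt$ be adapted and lie in a fixed interval $[1,\Lambda]$. When the speeds are functions of time and position, $Y$ corresponds to the equation
\begin{equation}\label{eq:main}
\partial_t h=\sum_{i=1}^k a_i(t,x)L_ih .
\end{equation}
For $k\ge2$ this equation has in general no symmetrizing measure, even if the coefficients do not depend on time.

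The scale invariant Harnack inequality for \eqref{eq:main} asserts that a non-negative solution in a space-time cylinder is bounded, on a smaller cylinder, by a constant times any of its values on a later one. The constant must not depend on the size of the cylinder or on the regularity of the $a_i$.

For symmetric diffusions the Harnack inequality is stable under bounded perturbations of the Dirichlet form, on very general spaces \cite{Mo,G,SC,BB2}. The aim of this paper is a stability theorem of the same generality for perturbations in \emph{non-divergence} form: if the inequality holds for $L_1+\dots+L_k$, then it holds for \eqref{eq:main}. For diffusions the product structure is not needed. It is enough that the $L_i$ commute.

The following equations are covered.

{\bf Example 1} (Fractals and manifolds) The equation
\[
\partial_th=a(t,x,y)\Delta_xh+b(t,x,y)\Delta_yh
\]
on $M_1\times M_2$, and its analogue with any number of factors. Each factor may be a Sierpi\'nski gasket or carpet, or a complete manifold with non-negative Ricci curvature. The walk dimensions may differ.

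{\bf Example 2} (Mixed structure) On $\R^{n_1}\times\dots\times\R^{n_k}$,
\[
\partial_th=\sum_{i=1}^k a_i(t,x)\operatorname{div}_{x_i}\bigl(A_i(x_i)\nabla_{x_i}h\bigr),
\]
where the $A_i$ are symmetric, measurable and uniformly elliptic.

{\bf Example 3} (The Krylov--Safonov theorem) By a lemma of Motzkin and Wasow \cite{MW}, every uniformly elliptic operator $\sum a_{jl}(t,x)\partial_j\partial_l$ on $\R^n$ can be written as $\sum_i a_i(t,x)\partial_{\xi_i}^2$. The finitely many vectors $\xi_i$ and the positive bounds on the $a_i$ depend only on $n$ and the ellipticity constants.

\begin{Rem}
Example 3 is the theorem of \cite{KS}. Examples 1 and 2 appear to be new for $k\ge2$. Equations that mix divergence and non-divergence terms do not satisfy the Harnack inequality in general, even in one space dimension \cite{CS}. Remark \ref{rem:sharp} shows that neither symmetry nor commutation can be dropped from our assumptions.
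\end{Rem}

We now state the results. Let $(M,d)$ be a metric space whose closed balls are compact, and let $\mu$ be a Radon measure with full support. Fix $\beta\ge1$ and $\Lambda\ge1$. We assume:
\begin{itemize}
\item[{\bf (A-1)}] $L_1,\dots,L_k$ generate conservative Feller semigroups $P^1_t,\dots,P^k_t$ on $M$ which are $\mu$-symmetric and commute with each other.
\end{itemize}
Put $Q_t:=P^1_t\cdots P^k_t$, and let $X$ be the Feller process with this semigroup. The other two assumptions concern $Q_t$ alone:
\begin{itemize}
\item[{\bf (A-2)}] there are $\kappa>1$ and $c>0$ such that
\[
Q_tf(x)\le c\,Q_{\kappa t}f(y)\quad\text{whenever } f\ge0 \text{ and } d(x,y)^\beta\le t;
\]
\item[{\bf (A-3)}] there are $\delta>0$ and $c>0$ such that
\[
Q_t\bigl(x,B(x,r)^c\bigr)\le c\,(t/r^\beta)^\delta\quad\text{for all }x\in M,\ t,r>0 .
\]
\end{itemize}
We consider two cases:
\begin{itemize}
\item[{\bf (C)}] $X$ has continuous paths;
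\item[{\bf (P)}] $M=M_1\times\dots\times M_k$ with the maximum metric, and $P^i_t$ comes from a Feller process $X^i$ on $M_i$.
\end{itemize}

On $\R\times M$ we use the measure $|\cdot|:=dt\otimes\mu$ and the metric
\[
\varrho\bigl((t,x),(s,y)\bigr):=|t-s|^{1/\beta}\vee d(x,y).
\]
Its balls are the cylinders $C(z,r)$. For $z=(t,x)$, the later cylinder is
\[
C^+(z,r):=C\bigl((t+\ell r^\beta,x),r\bigr),
\]
where $\ell$ is the constant fixed in \eqref{eq:ell}. Solutions of \eqref{eq:main} are understood in the mean value sense and are called \emph{caloric} (see Section \ref{sec:prelim}). This notion includes classical solutions and their uniform limits (Proposition \ref{prop:classical}).

\begin{Thm}[Harnack inequality]\label{thm:harnack}
Suppose that {\bf (A-1)}--{\bf (A-3)} and {\bf (C)} hold. Then there are constants $c,K>1$ such that for all $z\in\R\times M$, all $r>0$ and every non-negative function $h$ which is caloric in $C(z,Kr)$,
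\[
h(z_1)\le c\,h(z_2)\quad\text{for all }z_1\in C(z,\tfrac r2),\ z_2\in C^+(z,r).
\]
\end{Thm}

For a diffusion on an unbounded geodesic space with a doubling measure, the parabolic Harnack inequality is equivalent to the heat kernel bounds
\begin{equation}\label{eq:hk}
\frac{c_1}{\mu(B(x,t^{1/\beta}))}\,e^{-c_2(d(x,y)^\beta/t)^{\frac1{\beta-1}}}
\le q_t(x,y)\le
\frac{c_3}{\mu(B(x,t^{1/\beta}))}\,e^{-c_4(d(x,y)^\beta/t)^{\frac1{\beta-1}}}
\end{equation}
(see \cite{BGK}). These bounds give {\bf (A-3)}, and they give {\bf (A-2)} for every large $\kappa$. So Theorem \ref{thm:harnack} is the stability theorem announced above.

Conditions {\bf (A-2)} and {\bf (A-3)} pass to products. If the factors have metrics $d_i$ and exponents $\beta_i$, take $\beta=\max_i\beta_i$ and replace $d_i$ by $d_i^{\beta_i/\beta}$. The factors in Examples 1 and 2 satisfy \eqref{eq:hk} by \cite{BP,BB1,LY,A}. In Example 3 the kernel of $Q_t$ is Gaussian.

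The second theorem allows jumps. In it $\sP_w$ denotes the class of all time changed processes started at the space-time point $w$, while $T_A$ and $\tau_U$ are hitting and exit times.

\begin{Thm}[Krylov--Safonov estimate]\label{thm:ks}
Suppose that {\bf (A-1)}--{\bf (A-3)} hold, together with {\bf (C)} or {\bf (P)}. There are positive constants $c_1,c_2,\gamma,\alpha,K_0$ such that the following is true for all $z\in\R\times M$ and $r>0$.
\begin{itemize}
\item[(i)] If $A\subset C(z,r)$ is compact, $w\in C^+(z,r)$ and $\P\in\sP_w$, then
\[
\P\bigl(T_A<\tau_{C(z,K_0r)}\bigr)\ge c_1\Bigl(\frac{|A|}{|C(z,r)|}\Bigr)^{\gamma}.
\]
\item[(ii)] If $h$ is bounded on $\R\times M$ and caloric in $C(z,r)$, then
\[
|h(z_1)-h(z_2)|\le c_2\|h\|_\infty\Bigl(\frac{\varrho(z_1,z_2)}r\Bigr)^\alpha\quad\text{for all }z_1,z_2\in C(z,\tfrac r2).
\]
\end{itemize}
\end{Thm}

{\bf Example 4} (Subordinate Brownian motions) Let $\phi$ be a Bernstein function such that, for some $0<\delta_1\le\delta_2<1$,
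\[
c^{-1}\lambda^{\delta_1}\le\phi(\lambda t)/\phi(t)\le c\lambda^{\delta_2}\qquad(\lambda\ge1,\ t>0).
\]
By the heat kernel bounds of \cite{BGR}, the corresponding subordinate Brownian motion satisfies {\bf (A-2)} and {\bf (A-3)} with $\beta=2$ and $d(x,y)=\phi(|x-y|^{-2})^{-1/2}$. Hence Theorem \ref{thm:ks} applies to
\[
\partial_th=-\sum_i a_i(t,x)\,\phi_i(-\Delta_{x_i})h
\]
with unrelated functions $\phi_i$ of this kind. Any factor may be replaced by one of the diffusions above, or by a stable-like process with a measurable kernel as in \cite{CK}. The full Harnack inequality cannot be expected here, because it fails for a pair of independent stable processes \cite{BC}.

The main new ingredient is a Harnack inequality in the multidimensional time variable. Write $P_s:=P^1_{s_1}\cdots P^k_{s_k}$. We show that for $g\ge0$,
\begin{equation}\label{eq:intro-mh}
P_sg\le c\,P_{s+\sigma}\,g\qquad\text{if }\min_i s_i\ge t\text{ and }\sigma\in[t,Kt]^k .
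\end{equation}
The assumptions give this only when $\sigma$ lies on the diagonal, and the individual semigroups $P^i_t$ may be degenerate. Since $P_{s-S_t}g(Y_t)$ is a martingale, \eqref{eq:intro-mh} compares a smoothed law of $Y$ with the law of $X$. In case {\bf (C)} the smoothing can be removed after logarithmically many steps. This replaces the explicit barriers of the Euclidean theory, which have no counterpart on a fractal.

Kim and Mimica \cite{KM} proved the scale invariant Harnack inequality for a large class of subordinate Brownian motions. They pointed to the Krylov--Safonov estimate as the step on which the available methods for more general processes depend. For jump processes with non-degenerate kernels this estimate is obtained from a single jump \cite{BL}. H\"older estimates for singular Euclidean kernels are in \cite{BC,Ch}. When a diffusion is present, the classical route goes through the Aleksandrov maximum principle, and hence through convexity; see \cite{KS}, the recent paper \cite{CM}, and \cite{Ca} for manifolds with non-negative sectional curvature.

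In 2026 Hao and Zhang \cite{HZ} and Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu \cite{LM} proved Krylov estimates for kinetic equations without convexity, by smoothing the law of the process with a heat flow. A version for Euclidean stable noise is in \cite{Kin}, and a related use of the heat flow is in \cite{GR}. Working with adjoint solutions goes back at least to \cite{FS}. Section \ref{sec:occ} is a semigroup form of this method. Those papers use Euclidean translation structure, whereas we have only the semigroups. The covering and growth arguments in Section \ref{sec:harnack} follow \cite{KS}, and the oscillation argument follows \cite{BL}.

Two cases remain outside our results. The geometric stable processes of \cite{KM} do not satisfy {\bf (A-2)}, and for them the estimate in Theorem \ref{thm:ks}(i) is false. We also do not know whether Theorem \ref{thm:ks} holds for commuting jump generators without {\bf (P)}.

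The paper is arranged as follows. Section \ref{sec:prelim} defines the processes and the caloric functions. In Section \ref{sec:semi} we prove \eqref{eq:intro-mh} and estimate exit times. Section \ref{sec:occ} bounds occupation measures from above, using an elementary inequality proved in Appendix \ref{app}. Section \ref{sec:support} contains the lower bound for reaching a ball. The two theorems are proved in Section \ref{sec:harnack}.

{\bf Notation.} We write $V(x,r):=\mu(B(x,r))$, $\one:=(1,\dots,1)\in\R^k$ and $\langle f,g\rangle:=\int fg\,d\mu$. The letters $c,c_1,c_2,\dots$ denote positive constants which may change from one proof to the next. Unless we say otherwise, they depend only on $k$, $\Lambda$, $\beta$ and the constants in {\bf (A-2)} and {\bf (A-3)}. All functions are Borel.

\section{Preliminaries}\label{sec:prelim}

Assume {\bf (A-1)}. Let $\sD\subset C_0(M)$ be the intersection of the domains of the $L_i$, with the norm $\|f\|_\infty+\sum_i\|L_if\|_\infty$. This space is separable and invariant under every $P_s$. It is dense in $C_0(M)$, since it contains the range of $\prod_i n(n-L_i)^{-1}$ for every $n$.

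Each $P^i_t$ also acts as a strongly continuous contraction semigroup on $L^p(\mu)$ for $1\le p<\infty$. Let $p,q\in(1,\infty)$ be conjugate. If $f$ is in the $L^p$-domain of $L_i$ and $g\in L^q$, then symmetry and conservativeness give
\begin{equation}\label{eq:form}
-\langle L_if,g\rangle=\lim_{t\downarrow0}\frac1{2t}\iint\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr)P^i_t(x,dy)\mu(dx).
\end{equation}

Let $(Y,S)$ be the coordinate process on $D([0,\infty);M)\times C([0,\infty);\R^k)$. We denote by $\sP_x$ the set of laws $\P$ under which $Y_0=x$,
\[
S^i_t=\int_0^ta^i_u\,du\quad\text{with }1\le a^i_u\le\Lambda,
\]
and for every $f\in\sD$ the process
\begin{equation}\label{eq:mp}
f(Y_t)-\sum_{i=1}^k\int_0^tL_if(Y_u)\,dS^i_u
\end{equation}
is a martingale. We use the augmented natural filtration and take the $a^i$ progressively measurable. The process $X$, with $S_t=t\one$, belongs to $\sP_x$. In case {\bf (P)} the multiparameter time changes from the Introduction solve \eqref{eq:mp}; see \cite[Chapter 6]{EK}.

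The class is stable under conditioning. If $T$ is a bounded stopping time, then the conditional law of $(Y_{T+\cdot},S_{T+\cdot}-S_T)$ given $\mathcal F_T$ belongs almost surely to $\sP_{Y_T}$. This follows from optional stopping and the separability of $\sD$, as in \cite[Theorem 1.2.10]{SV}. All our estimates are uniform over $\sP_x$, so they may be applied conditionally at stopping times. This takes the place of the strong Markov property.

\begin{Lem}\label{lem:dynkin}
Let $(t,s)\mapsto F(t,s)$ be continuous with values in $\sD$ and continuously differentiable with values in $C_0(M)$. Then under every $\P\in\sP_x$,
\[
F(t,S_t)(Y_t)-\int_0^t\Bigl(\partial_tF+\sum_ia^i_u(\partial_{s_i}+L_i)F\Bigr)(u,S_u)(Y_u)\,du
\]
is a martingale.
\end{Lem}
\begin{proof}
Take a partition $(t_j)$ and put $f_j=F(t_j,S_{t_j})$. Split the $j$-th increment as
\[
(f_{j+1}-f_j)(Y_{t_{j+1}})+\bigl(f_j(Y_{t_{j+1}})-f_j(Y_{t_j})\bigr).
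\]
Apply the chain rule to the first term. Apply \eqref{eq:mp}, conditionally on $\mathcal F_{t_j}$, to the second. Then let the mesh tend to zero and use bounded convergence.
\end{proof}

In particular, if $s\in(0,\infty)^k$ and $T$ is a stopping time with $\Lambda T\le\min_is_i$, then
\begin{equation}\label{eq:mart}
P_sg(x)=\E\bigl[P_{s-S_T}\,g(Y_T)\bigr]\qquad(\P\in\sP_x).
\end{equation}
For $g\in\sD$ this is Lemma \ref{lem:dynkin}. Both sides are integrals of $g$ against probability measures, so \eqref{eq:mart} holds for all bounded $g$.

For $z=(t,x)$ we put $\sP_z:=\sP_x$ and consider the space-time process $Z_u:=(t-u,Y_u)$. For $U\subset\R\times M$ open and $A\subset\R\times M$ compact let
\[
\tau_U:=\inf\{u\ge0:Z_u\notin U\},\qquad T_A:=\inf\{u\ge0:Z_u\in A\}.
\]
For a ball $B\subset M$, $\tau_B$ is the exit time of $Y$ from $B$.

A bounded function $h$ on $\R\times M$ is \emph{caloric} in an open set $D$ if
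\begin{equation}\label{eq:caloric}
\inf_{\P\in\sP_z}\E\,h(Z_{\tau_U})\le h(z)\le\sup_{\P\in\sP_z}\E\,h(Z_{\tau_U})
\end{equation}
for every open set $U$ with compact closure in $D$ and every $z\in U$. In case {\bf (C)} the paths of $Y$ are continuous (Lemma \ref{lem:exit}). There we only require $h$ to be defined and locally bounded in $D$. A caloric function that does not depend on time is called \emph{harmonic}.

Suppose that $h$ has the mean value property $h(z)=\E_zh(Z_{\tau_U})$ for some family $\P_z\in\sP_z$, for instance one with $a^i_u=a_i(Z_u)$. Then $h$ is caloric. Thus no uniqueness for the martingale problem is needed.

\section{The multiparameter semigroup}\label{sec:semi}

From now on we assume {\bf (A-1)}--{\bf (A-3)}.

\begin{Lem}\label{lem:basic}
The measure $\mu$ is doubling, and
\begin{equation}\label{eq:upper}
Q_t(x,dy)\le c\,V(x,t^{1/\beta})^{-1}\mu(dy).
\end{equation}
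There is $\ell_0\ge1$ with the following property. For all $\theta\in(0,1]$ and $m\ge1$ there is $c(\theta,m)>0$ such that
\begin{equation}\label{eq:lower}
Q_t\bigl(x,B(y,\theta r)\bigr)\ge c(\theta,m)\quad\text{if }d(x,y)\le r\text{ and }\ell_0r^\beta\le t\le mr^\beta .
\end{equation}
\end{Lem}
\begin{proof}
Integrating {\bf (A-2)} over $y\in B(x,t^{1/\beta})$ gives \eqref{eq:upper}.

By {\bf (A-3)} there is $\eps>0$ such that, with $u=\eps r^\beta$, we have $Q_u1_{B(x,2r)}\ge\frac12$ on $B(x,r)$. Choose $n$ with $\kappa^n\eps\ge4^\beta$ and put $\ell'=\kappa^{n+1}\eps$. For $f\ge0$, symmetry and $n+1$ applications of {\bf (A-2)} give
\begin{equation}\label{eq:ndl}
\int_{B(x,r)}f\,d\mu\le2\int_{B(x,2r)}Q_uf\,d\mu\le c_1V(x,2r)\,Q_{\ell'r^\beta}f(x).
\end{equation}
Take $f=1_{B(x,r)}$ and use \eqref{eq:upper}. Since $\ell'\ge4^\beta$, we get $V(x,4r)\le c_2V(x,2r)$, so $\mu$ is doubling.

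Finally let $\ell_0=2^\beta\ell'$. Apply \eqref{eq:ndl} with the radius $(t/\ell')^{1/\beta}\ge2r$ and $f=1_{B(y,\theta r)}$. Together with doubling this gives \eqref{eq:lower}.
\end{proof}

\begin{Prop}\label{prop:mh}
For every $K\ge1$ there is $c=c(K)$ such that
\[
P_sg(x)\le c\,P_{s+\sigma}\,g(x)
\]
for all $g\ge0$, $x\in M$, $t>0$, $s\in[t,\infty)^k$ and $\sigma\in[t,Kt]^k$.
\end{Prop}
\begin{proof}
Let $u=t/(2\kappa)$, $v=(\kappa-1)u$ and $B=B(x,u^{1/\beta})$. If $\min_is'_i\ge u$, we may apply {\bf (A-2)} to $P_{s'-u\one}\,g$. This gives, for $y\in B$,
\begin{equation}\label{eq:two}
P_{s'}g(x)\le c_1P_{s'+v\one}\,g(y)\quad\text{and}\quad P_{s'}g(y)\le c_1P_{s'+v\one}\,g(x).
\end{equation}
Put $\sigma'=\sigma-2v\one$. Since $2v\le t$, we have $\sigma'\in[0,Kt]^k$. The first inequality in \eqref{eq:two} says that $P_sg(x)1_B\le c_1P_{s+v\one}\,g$. Apply $P_{\sigma'}$ to both sides, integrate over $B$, and use the second inequality:
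\[
P_sg(x)\,\langle P_{\sigma'}1_B,1_B\rangle\le c_1\int_BP_{s+\sigma'+v\one}\,g\,d\mu\le c_1^2\,\mu(B)\,P_{s+\sigma}\,g(x).
\]

Let $T=Kt\vee\ell_0u$. On $L^2(\mu)$ the operator
\[
P_{\sigma'}-Q_T=P_{\sigma'}(I-P_{T\one-\sigma'})
\]
is a product of two commuting non-negative self-adjoint operators, so it is non-negative. By \eqref{eq:lower},
\[
\langle P_{\sigma'}1_B,1_B\rangle\ge\langle Q_T1_B,1_B\rangle\ge c_2(K)\,\mu(B),
\]
and the claim follows.
\end{proof}

\begin{Lem}\label{lem:exit}
For all $\P\in\sP_x$ and $t,r>0$,
\begin{equation}\label{eq:exit}
\P(\tau_{B(x,r)}\le t)\le c\,(t/r^\beta)^\delta .
\end{equation}
In case {\bf (C)} the paths of $Y$ are almost surely continuous, and
\begin{equation}\label{eq:exp}
Q_t\bigl(x,B(x,r)^c\bigr)\le c_1\exp\bigl(-c_2\,r\,t^{-1/\beta}\bigr).
\end{equation}
\end{Lem}
\begin{proof}
We may assume that $t/r^\beta$ is so small that $Q_{t/2}(y,B(y,r/2))\ge\frac12$ for all $y$. Let $g=1_{B(x,r/2)^c}$, $T=\tau_{B(x,r)}\wedge t$ and $s=(\Lambda+1)t\one$. Then $s-S_T\in[t,(\Lambda+1)t]^k$, so Proposition \ref{prop:mh} gives $Q_{t/2}\,g\le cP_{s-S_T}\,g$. Also $Q_{t/2}\,g(Y_T)\ge\frac12$ on $\{\tau_{B(x,r)}\le t\}$. Therefore \eqref{eq:mart} yields
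\begin{equation}\label{eq:exit2}
\P(\tau_{B(x,r)}\le t)\le c\,Q_{(\Lambda+1)t}\bigl(x,B(x,r/2)^c\bigr),
\end{equation}
and \eqref{eq:exit} follows from {\bf (A-3)}.

Assume {\bf (C)}. By \eqref{eq:exit} applied to $X$, there is $K$ such that, from any starting point, $X$ travels a distance $Kt^{1/\beta}$ by time $t$ with probability at most $\frac12$. By path continuity and the strong Markov property, it travels a distance $nKt^{1/\beta}$ by time $t$ with probability at most $2^{-n}$. This is \eqref{eq:exp}.

By \eqref{eq:exit2} and \eqref{eq:exp}, the probability that $Y$ has a jump larger than $2r$ in $(j/n,(j+1)/n]$ is at most $c_3\exp(-c_4rn^{1/\beta})$. Summing over $j\le nT$ and letting $n\to\infty$, we see that $Y$ has no jumps before any fixed time $T$.
\end{proof}

\section{Occupation measure}\label{sec:occ}

By doubling there is $N$ such that $V(x,R)\le c(R/r)^NV(x,r)$ for $r\le R$. We fix $p=1+\eps$ with
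\[
0<\eps\le\frac1{8k\Lambda^2},\qquad N\eps<\beta,
\]
and let $q$ be the conjugate exponent. On the convex cone
\[
\Gamma:=\{m=(m_0,\dots,m_k):0\le m_0\le m_i\le\Lambda m_0\text{ for }1\le i\le k\}
\]
define
\[
\Psi(m):=m_0^p-3\eps\,m_0^{p-2}\sum_{i=1}^km_i^2,\qquad\Psi(0):=0 .
\]
This function is continuously differentiable on $\Gamma$, and
\begin{equation}\label{eq:psi}
\tfrac58m_0^p\le\Psi(m)\le m_0^p,\qquad|\nabla\Psi(m)|\le c\,m_0^\eps .
\end{equation}
Lemma \ref{lem:two-point} shows that for all $m,m'\in\Gamma$ and \emph{each} $i\in\{1,\dots,k\}$,
\begin{equation}\label{eq:two-point}
\bigl(\nabla\Psi(m)-\nabla\Psi(m')\bigr)\cdot(m-m')\le3\,(m_i-m_i')\bigl(m_0^\eps-(m_0')^\eps\bigr).
\end{equation}

\begin{Prop}\label{prop:krylov}
For all $z=(t_0,x)$, $\P\in\sP_z$, $T>0$ and $f\ge0$,
\[
\E\int_0^Tf(Z_t)\,dt\le c\,T\Bigl(\frac1{T\,V(x,T^{1/\beta})}\int_{\R\times M}f^q\,dt\,d\mu\Bigr)^{1/q}.
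\]
\end{Prop}
\begin{proof}
Let $\omega(s)$ be the $L^p$-norm of the density of $Q_s(x,\cdot)$. It is non-increasing in $s$. By \eqref{eq:upper} we have $\omega(s)^p\le cV(x,s^{1/\beta})^{-\eps}$. Since $N\eps<\beta$,
\begin{equation}\label{eq:omega}
\int_0^T\omega(s)^p\,ds\le c\,T\,V(x,T^{1/\beta})^{-\eps}.
\end{equation}

We first regularize the law of $Y$. Fix $n\geq 1$ and let
\[
\sR:=\prod_in(n-L_i)^{-1}=\int_{[0,\infty)^k}n^ke^{-n(\sigma_1+\dots+\sigma_k)}P_\sigma\,d\sigma .
\]
This is a symmetric Markov kernel commuting with every $P_s$. We have $L_i\sR=n(\sR-\sR^{(i)})$, where $\sR^{(i)}$ is the product with the $i$-th factor omitted. So $L_i\sR$ is bounded on $L^p$, and $L_i\sR g\le n\sR g$ for $0\le g\in C_0(M)$. By \eqref{eq:mp} and Gronwall's lemma,
\begin{equation}\label{eq:gron}
\E\,\sR g(Y_t)\le e^{k\Lambda nt}\,\sR g(x).
\end{equation}
The density of $P_\sigma(x,\cdot)$ has $L^p$-norm at most $\omega(\min_i\sigma_i)$. Hence $\sR(x,\cdot)$ has a density in $L^p$, by \eqref{eq:omega}.

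Put $a^0\equiv1$. For $0\le j\le k$ let $m_j(t)$ be the density of the measure
\[
g\mapsto\E\bigl[a^j_t\,\sR^2g(Y_t)\bigr].
\]
By \eqref{eq:gron}, $m_j(t)$ is the image under $\sR$ of a function whose $L^p$-norm is bounded for $t\le T$. Thus $m_j(t)$ and $L_im_j(t)$ are bounded in $L^p$ for $t\le T$. They are weakly, hence strongly, measurable in $t$. The vector $m(t)$ takes values in $\Gamma$. Applying \eqref{eq:mp} to $\sR^2g$ with $g\in C_c(M)$, we get
\begin{equation}\label{eq:adj}
m_0(t)=m_0(0)+\int_0^t\sum_{i=1}^kL_im_i(u)\,du\quad\text{in }L^p .
\end{equation}

Now let $m^s(t):=Q_sm(t)$, which again takes values in $\Gamma$. Set
\[
I(s,t):=\int\Psi(m^s(t))\,d\mu,\qquad J(s,t):=\|m_0^s(t)\|_p^p,
\]
\[
e(s,t):=\sum_{i=1}^k\bigl\langle L_im_i^s(t),\,m_0^s(t)^\eps\bigr\rangle .
\]
The function $e$ is bounded and measurable on $[0,T]^2$. Since $Q_s$ commutes with each $L_i$, the vector $m^s$ also satisfies \eqref{eq:adj}. Hence $J$ is Lipschitz in $t$, and $\partial_tJ=p\,e$ for almost every $t$.

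The map $s\mapsto m^s(t)$ is continuously differentiable in $L^p$, with derivative $\sum_iL_im^s(t)$. By \eqref{eq:psi} the chain rule applies to $I$. Using \eqref{eq:form} and \eqref{eq:two-point} separately for each $i$, we obtain
\[
\partial_sI=\sum_{i=1}^k\sum_{j=0}^k\bigl\langle L_im_j^s,\,\partial_j\Psi(m^s)\bigr\rangle\ge3e .
\]
Integrate over the triangle $\{s,t\ge0,\ s+t\le T\}$:
\[
\int_0^T\bigl(I(T-t,t)-I(0,t)\bigr)dt\ge\frac3p\int_0^T\bigl(J(s,T-s)-J(s,0)\bigr)ds .
\]
Since $I\le J\le\frac3pJ$, the terms on the hypotenuse can be dropped. Also $I\ge\frac58J$ and $J(s,0)\le\omega(s)^p$. Therefore
\[
\int_0^T\|m_0(t)\|_p^p\,dt\le5\int_0^T\omega(s)^p\,ds .
\]

For $0\le f\in C_c(\R\times M)$, H\"older's inequality and \eqref{eq:omega} now give the asserted bound with $\sR^2f$ in place of $f$ on the left. The constant does not depend on $n$, and $\sR^2f\to f$ uniformly as $n\to\infty$. So the occupation measure of $Z$ up to time $T$ has a density in $L^p$ with the corresponding norm bound. This proves the estimate for all $f\ge0$.
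\end{proof}

We can now relate caloric functions to the equation. Let $\sD_1$ be the set of bounded functions $h$ such that $t\mapsto h(t,\cdot)$ is continuous with values in $\sD$ and continuously differentiable with values in $C_0(M)$.

\begin{Prop}\label{prop:classical}
Let $h_n\in\sD_1$ converge uniformly to $h$. Suppose that there are functions $a^n\colon\R\times M\to[1,\Lambda]^k$ such that
\[
\partial_th_n-\sum_ia^n_iL_ih_n\to0\quad\text{in }L^q(D).
\]
Then $h$ is caloric in $D$. In particular, every $h\in\sD_1$ that solves \eqref{eq:main} almost everywhere in $D$ is caloric in $D$.
\end{Prop}
\begin{proof}
Fix $U$ and $z$ as in \eqref{eq:caloric}, and let $g\in\sD_1$. For $b\in[1,\Lambda]^k$ put $G_b=\sum_ib_iL_ig-\partial_tg$. Let $G=\min_b|G_b|$, and let $b(w)$ be a Borel choice of a minimizer at $w$.

Write $u_j=\lfloor ju\rfloor/j$. Define $\P^j\in\sP_z$ by using the speeds $b(Z_{u_j})$ at time $u$. Thus on each interval of length $1/j$ we run a Feller process with semigroup $(P_{vb})_{v\ge0}$. By Lemma \ref{lem:dynkin},
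\[
\bigl|\E^jg(Z_{\tau_U})-g(z)\bigr|\le\E^j\int_0^{\tau_U}\Bigl(G(Z_u)+2\sup_b\bigl|G_b(Z_u)-G_b(Z_{u_j})\bigr|\Bigr)du .
\]
The time $\tau_U$ is bounded, and the $G_b$ are bounded and uniformly equicontinuous on bounded time intervals. By \eqref{eq:exit} the contribution of the second term tends to $0$ as $j\to\infty$. By Proposition \ref{prop:krylov} the first term contributes at most $c(z,U)\|G\|_{L^q(U)}$. Take $g=h_n$ and let $n\to\infty$.
\end{proof}

\section{Support estimates}\label{sec:support}

In this section and the next we assume in addition that {\bf (C)} or {\bf (P)} holds. We show that no choice of the clocks keeps $Y$ away from a given ball. Put $\ell_1:=2\ell_0$.

\begin{Prop}\label{prop:support}
For all $\theta\in(0,1)$ and $m\ge\ell_1$ there are constants $c,K>0$, depending also on $\theta$ and $m$, such that
\[
\P\bigl(Y_t\in B(y,\theta r),\ t<\tau_{B(x,Kr)}\bigr)\ge c
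\]
whenever $d(x,y)\le r$, $\ell_1r^\beta\le t\le mr^\beta$ and $\P\in\sP_x$.
\end{Prop}
\begin{proof}
It suffices to prove $\P(Y_t\in B(y,\theta r))\ge2c$, since by \eqref{eq:exit} we can then choose $K$ with $\P(\tau_{B(x,Kr)}\le t)\le c$. In this proof constants may depend on $\theta$ and $m$.

\emph{Case {\bf (C)}.} Let $g=1_{B(y,\theta r/2)}$, $s>0$ and $0<u\le s/(\Lambda+1)$. All coordinates of $s\one-S_u$ are at least $u$, and $S_u-\frac u2\one\in[\frac u2,\Lambda u]^k$. By \eqref{eq:mart} and Proposition \ref{prop:mh}, for every starting point $x'$ and every law in $\sP_{x'}$,
\begin{equation}\label{eq:step}
Q_sg(x')=\E\,P_{s\one-S_u}\,g(Y_u)\le c_1\,\E\,Q_{s-u/2}\,g(Y_u).
\end{equation}
The constant $c_1\ge1$ does not depend on $s$ or $u$.

Let $\eta\in(0,1)$. Choose a decreasing geometric sequence $s_0,\dots,s_n$ with
\[
s_0=\frac t2+\eta r^\beta,\qquad s_n=\eta r^\beta,\qquad\frac{s_{j+1}}{s_j}\ge1-\frac1{2(\Lambda+1)} .
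\]
This is possible with $n\le c_2(1+\log\frac1\eta)$. The numbers $u_j=2(s_j-s_{j+1})$ satisfy $u_j\le s_j/(\Lambda+1)$ and add up to $t$. Apply \eqref{eq:step} conditionally on the consecutive time intervals of lengths $u_j$. Together with \eqref{eq:lower} this gives
\[
\E\,Q_{\eta r^\beta}\,g(Y_t)\ge c_1^{-n}\,Q_{s_0}g(x)\ge c_3\,\eta^{c_4}.
\]
On the other hand, \eqref{eq:exp} gives $Q_{\eta r^\beta}\,g\le c_5\exp(-c_6\eta^{-1/\beta})$ outside $B(y,\theta r)$. Hence
\[
\P\bigl(Y_t\in B(y,\theta r)\bigr)\ge c_3\,\eta^{c_4}-c_5\exp\bigl(-c_6\eta^{-1/\beta}\bigr).
\]
The constants do not depend on $\eta$, so the right side is positive once $\eta$ is small enough.

\emph{Case {\bf (P)}.} Let $T=(\Lambda+1)t$, and let $B=B_1\times\dots\times B_k$ be the closed ball with center $y$ and radius $\theta r/2$. We first claim that
\begin{equation}\label{eq:confine}
\P_x\bigl(X_u\in B\text{ for all }u\in[t,T]\bigr)\ge c_1 .
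\end{equation}
Let $K'\ge2$, $\rho=\theta r/(2K')$ and $t_1=\ell_0\rho^\beta$. Start $X$ anywhere in $B(y,\rho)$. By \eqref{eq:lower} it lies in $B(y,\rho)$ at time $t_1$ with probability at least $c_2$, where $c_2$ does not depend on $K'$. By \eqref{eq:exit} we can fix $K'$ so that it leaves $B$ by time $t_1$ with probability at most $c_2/2$. Also $Q_t(x,B(y,\rho))\ge c_3$, by \eqref{eq:lower}. The ratio $T/t_1$ is bounded, so the Markov property gives \eqref{eq:confine}.

For $s\in[0,\infty)^k$ and $x'\in M$ define
\[
F(s,x'):=\prod_{i=1}^k\P_{x'_i}\bigl(X^i_{u-s_i}\in B_i\text{ for all }u\in[t,T]\text{ with }u\ge s_i\bigr).
\]
Then $F(0,x)\ge c_1$, and $F(s,\cdot)\le1_B$ for $s\in[t,T]^k$. By the Markov property,
\[
P_\sigma\bigl[F(s+\sigma,\cdot)\bigr](x')=\prod_{i=1}^k\P_{x'_i}\bigl(X^i_{u-s_i}\in B_i\text{ for all }u\in[t,T]\text{ with }u\ge s_i+\sigma_i\bigr).
\]
This is non-decreasing in each $\sigma_i$.

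For $w\in C_c^\infty((0,t)^k)$ and a bounded function $H$ on $[0,\infty)^k\times M$ put
\[
H_w(s,\cdot):=\int w(\sigma)\,P_\sigma\bigl[H(s+\sigma,\cdot)\bigr]\,d\sigma .
\]
If $H(s,x')=\varphi(s)f(x')$ with $\varphi\in C_c^\infty(\R^k)$ and $f\in\sD$, integration by parts gives $(\partial_{s_i}+L_i)H_w=-H_{\partial_iw}$. So by Lemma \ref{lem:dynkin},
\[
\E\,H_w(S_t,Y_t)-H_w(0,x)=-\sum_i\E\int_0^tH_{\partial_iw}(S_u,Y_u)\,dS^i_u .
\]
Both sides are integrals of $H$ against finite signed measures. Hence the identity holds for all bounded $H$, and in particular for $F$.

Let $w$ be a probability density. By the monotonicity above, $F_{\partial_iw}\le0$ and $F_w(0,x)\ge F(0,x)$. Therefore $\E\,F_w(S_t,Y_t)\ge c_1$. Choose $\psi\in C_c(M)$ with $1_B\le\psi\le1_{B(y,\theta r)}$. For $\sigma$ in the support of $w$ we have $S_t+\sigma\in[t,T]^k$, and so
\[
c_1\le\E\int w(\sigma)P_\sigma\psi(Y_t)\,d\sigma .
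\]
Letting the support of $w$ shrink to $0$, we get $\P(Y_t\in B(y,\theta r))\ge\E\,\psi(Y_t)\ge c_1$.
\end{proof}

\section{Hitting probabilities and Harnack inequality}\label{sec:harnack}

The measure $|\cdot|$ is doubling on $(\R\times M,\varrho)$. So the Lebesgue differentiation theorem and the $5r$-covering lemma hold for cylinders \cite[Chapter 1]{H}. We fix
\begin{equation}\label{eq:ell}
\ell:=1+2^\beta+(2+3^\beta)\ell_1 .
\end{equation}

\begin{Lem}\label{lem:dense}
There is $\eta\in(0,1)$ with the following property. Let $z=(t,x)$, let $A$ be compact, and suppose that
\begin{equation}\label{eq:dense}
|C(z,r)\setminus A|\le\eta\,|C(z,r)| .
\end{equation}
Then $\P(T_A<\tau_{C(z,r)})\ge\frac12$ for all $y\in B(x,r/2)$ and $\P\in\sP_{(t,y)}$.
\end{Lem}
\begin{proof}
By \eqref{eq:exit} there is $c_1\in(0,1)$ such that, with $T=c_1r^\beta$, we have $\P(\tau_{B(y,r/2)}\le T)\le\frac14$. On the event $\{\tau_{B(y,r/2)}>T,\ T_A>T\}$ the process $Z$ spends all of $[0,T]$ in $C(z,r)\setminus A$. By Proposition \ref{prop:krylov} and doubling, this event has probability at most $c_2\eta^{1/q}$. Choose $\eta$ so that this is at most $\frac14$.
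\end{proof}

We say that $A$ \emph{fills} $C(z,r)$ if \eqref{eq:dense} holds.

\begin{Lem}\label{lem:spread}
There are constants $c,\vartheta>0$ and $m,K\ge1$ with the following property. Let $r_*>0$, and let $A$ be a compact set with $|A|>0$ which fills no cylinder $C(z,r_*)$ with $z\in A$. Then there is a compact set $A'$ such that:
\begin{itemize}
\item[(a)] $|A'|\ge(1+\vartheta)|A|$;
\item[(b)] every point of $A'$ is within $\varrho$-distance $mr_*$ of $A$;
\item[(c)] $\P(T_A<\tau_{C(w,Kr_*)})\ge c$ for all $w\in A'$ and $\P\in\sP_w$.
\end{itemize}
\end{Lem}
\begin{proof}
For a density point $z\in A$, let $r_z$ be the largest of the numbers $2^{-j}r_*$, $j\ge0$, such that $A$ fills $C(z,r_z/2)$. Then $A$ does not fill $C(z,r_z)$. Let $O$ be the union of the cylinders $C(z,r_z)$. It contains almost all of $A$. Choose a disjoint subfamily $C(z_j,r_j)$ such that the $C(z_j,5r_j)$ cover $O$. Then
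\[
|O\setminus A|\ge\eta\sum_j|C(z_j,r_j)|\ge c_1|O|,
\]
so $|O|\ge(1+c_1)|A|$.

Let $m>\ell_1$. For a density point $z=(t,x)$ put
\[
C'_z:=(t+\ell_1r_z^\beta,\ t+mr_z^\beta)\times B(x,r_z),\qquad O':=\bigcup_zC'_z .
\]
We claim that $|O'|\ge\lambda|O|$, where $\lambda=(m-\ell_1)/(m+1)$. Fix $y\in M$ and consider the sections over $y$. The section of $O$ is covered by the intervals $(t-r_z^\beta,t+mr_z^\beta)$ with $y\in B(x,r_z)$. The section of $O'$ is the union of their right-hand portions of relative length $\lambda$. Extend each component of the latter section to the left, until its length is multiplied by $1/\lambda$. The extended intervals cover the section of $O$, and Fubini's theorem gives the claim.

Fix $m$ so large that $\lambda(1+c_1)>1$, and write $\lambda(1+c_1)=1+2\vartheta$. Then $O'$ has a compact subset $A'$ satisfying (a), and (b) holds because $\beta\ge1$.

Let $w=(t',x')\in C'_z$. By Proposition \ref{prop:support}, with probability at least $c_2$ the process $Y$ is in $B(x,r_z/4)$ at time $t'-t$ and has not left $B(x',c_3r_z)$. At this moment the time coordinate of $Z$ equals $t$. Lemma \ref{lem:dense}, applied to $C(z,r_z/2)$, then gives (c).
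\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ks}(i)]
We may assume that $\xi:=|A|/|C(z,r)|>0$. Let $c_1\ge1$ be a constant with $|C(z,2r)|\le c_1|C(z,r)|$. With $\vartheta$ and $m$ from Lemma \ref{lem:spread}, let $n_*$ be the least integer such that $(1+\vartheta)^{n_*}\xi>c_1$. Then
\[
1\le n_*\le c_2\bigl(1+\log\tfrac1\xi\bigr).
\]
Put $r_*=r/(mn_*)$.

Starting from $A_0=A$, define $A_{n+1}=A_n'$ as long as Lemma \ref{lem:spread} applies. By (b), $A_n\subset C(z,2r)$ for $n\le n_*$. By (a) and the choice of $n_*$, the construction must stop at some $n<n_*$. So there is $\bar z=(\bar t,\bar x)\in C(z,2r)$ such that $A_n$ fills $C(\bar z,r_*)$.

Next we bring the process from $w=(t',x')\in C^+(z,r)$ to this cylinder. Let $r_j=2^jr_*$, and let $J\ge0$ be the largest integer with $r_J\le r$. We ask that $Z$ pass successively through the sets
\[
\{\bar t+2\ell_1r_j^\beta\}\times B(\bar x,r_j),\quad j=J,J-1,\dots,0,\qquad\text{and then}\quad\{\bar t\}\times B(\bar x,r_*/2).
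\]
We have $d(x',\bar x)\le3r$. By \eqref{eq:ell}, the duration of the first step lies between $\ell_1(3r)^\beta$ and $2\ell r^\beta$. So Proposition \ref{prop:support} applies to it, with radius $3r$ and $\theta=\frac16$. The step that starts in $B(\bar x,r_j)$ has duration between $\ell_1r_j^\beta$ and $2\ell_1r_j^\beta$. So the proposition applies to it, with radius $r_j$ and $\theta=\frac12$.

After these $J+2$ steps, Lemma \ref{lem:dense} takes $Z$ to $A_n$. Then (c) takes it successively to $A_{n-1},\dots,A_0$. Each step succeeds with conditional probability at least $c_3\in(0,1)$, and does so inside $C(z,K_0r)$ for a suitable constant $K_0$. Since $J\le\log_2(mn_*)$,
\[
\P\bigl(T_A<\tau_{C(z,K_0r)}\bigr)\ge c_3^{\,J+3+n_*}\ge c_4\,\xi^\gamma . \qedhere
\]
\end{proof}

We may and do assume that $K_0\geq \ell+2$, so that $C^+(z,r)\subset C(z,K_0r)$. By \eqref{eq:ell}, the cylinders $C(z,r)$ and $C^+(z,r)$ are disjoint.

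\begin{proof}[Proof of Theorem \ref{thm:ks}(ii)]
Fix $w=(t,x)\in C(z,r/2)$, and let $0<\theta\le1/(2K_0+2\ell)$. For $n\in\mathbb Z$ put
\[
r_n=\theta^nr/4,\qquad C_n=C(w,r_n),\qquad M_n=\sup_{C_n}h,\qquad\omega_n=M_n-\inf_{C_n}h .
\]
Let $n\ge0$ and $w^-=(t-\ell r_{n+1}^\beta,x)$. Then $C_{n+1}=C^+(w^-,r_{n+1})$, and
\[
W:=C(w^-,K_0r_{n+1})\subset C(w,r_n/2).
\]
After replacing $h$ by $-h$ if necessary, we can find a compact set $A\subset C(w^-,r_{n+1})$, with at least a third of the measure of this cylinder, on which $h\le M_n-\omega_n/2$.

Start $Z$ at a point $w'\in C_{n+1}$, and let $\tau=\tau_{W\setminus A}$. By part (i), $Z_\tau\in A$ with probability at least a constant $c_1\in(0,1)$. Since $\tau\le2(K_0r_{n+1})^\beta$, \eqref{eq:exit} gives
\[
\P(Z_\tau\notin C_{n-j+1})\le c_2\,\theta^{j\beta\delta}\qquad(j\ge1).
\]
Neither $c_1$ nor $c_2$ depends on $\theta$. On $C_{n-j}$ we have $h\le M_n+\omega_{n-j}$. So the upper bound in \eqref{eq:caloric} yields
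\[
h(w')\le M_n-\frac{c_1}2\,\omega_n+c_2\sum_{j\ge1}\theta^{j\beta\delta}\omega_{n-j},
\]
and therefore
\[
\omega_{n+1}\le\Bigl(1-\frac{c_1}2\Bigr)\omega_n+c_2\sum_{j\ge1}\theta^{j\beta\delta}\omega_{n-j}.
\]

Let $b=1-c_1/4$, and fix $\theta$ so small that $c_2\sum_{j\ge1}(\theta^{\beta\delta}/b)^j\le c_1/4$. The bound $\omega_n\le2\|h\|_\infty b^n$ is trivial for $n\le0$, and it follows by induction for all $n$. This gives (ii) with $\alpha=\log b/\log\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Take $K=2K_0$, write $C=C(z,r)$, and fix $z_2\in C^+(z,r)$. Adding a small constant to $h$ and then dividing by $h(z_2)$, we may assume that $h(z_2)=1$.

Let $A\subset C\cap\{h\ge\lambda\}$ be compact. Apply the lower bound in \eqref{eq:caloric} with $U=C(z,K_0r)\setminus A$, together with Theorem \ref{thm:ks}(i). This gives $1\ge c\lambda(|A|/|C|)^\gamma$, and hence
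\begin{equation}\label{eq:weak}
|C\cap\{h\ge\lambda\}|\le c_1\lambda^{-1/\gamma}|C|\qquad(\lambda>0).
\end{equation}

Suppose that $w\in C(z,\frac34r)$ and $h(w)=\lambda>0$. Put
\[
\rho(\lambda):=c_2\,r\,\lambda^{-1/(\gamma(N+\beta))},
\]
and assume that $\rho:=\rho(\lambda)\le r/8$. By doubling, $|C(w,\rho)|\ge c_3(\rho/r)^{N+\beta}|C|$. So if the constant $c_2$ is large enough, \eqref{eq:weak} shows that some compact set $A\subset C(w,\rho)\cap\{h\le\lambda/2\}$ fills $C(w,\rho)$.

Let $H\ge\lambda$ be the supremum of $h$ over the closure of $C(w,\rho)$. The paths of $Z$ are continuous. So Lemma \ref{lem:dense} and the upper bound in \eqref{eq:caloric}, with $U=C(w,\rho)\setminus A$, give
\[
\lambda\le\tfrac12\cdot\tfrac\lambda2+\tfrac12H .
\]
Thus $H\ge\frac32\lambda$. Hence there is a point $w'$ with $\varrho(w,w')\le\rho(\lambda)$ and $h(w')\ge\frac43\lambda$.

Choose a constant $\lambda_0$ such that $\sum_{j\ge0}\rho\bigl((4/3)^j\lambda_0\bigr)\le r/8$. If $h(z_1)\ge\lambda_0$ at some $z_1\in C(z,r/2)$, we can repeat the last step indefinitely. This produces a sequence in $C(z,\frac34r)$ along which $h\to\infty$, contradicting the local boundedness of $h$. Therefore $h<\lambda_0$ on $C(z,r/2)$.
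\end{proof}

\begin{Cor}\label{cor:elliptic}
Under the assumptions of Theorem \ref{thm:harnack}, every non-negative function $h$ which is harmonic in $B(x,Kr)$ satisfies
\[
\sup_{B(x,r/2)}h\le c\inf_{B(x,r)}h .
\]
Every non-negative function which is harmonic in $M$ is constant.
\end{Cor}
\begin{proof}
The first statement is Theorem \ref{thm:harnack} for functions that do not depend on time. For the second, apply it to $h-\inf_Mh$ and let $r\to\infty$.
\end{proof}

\begin{Rem}\label{rem:sharp}
Both structural parts of {\bf (A-1)} are needed. In the two examples below $M=\R$ and $(L_1+L_2)f=2f''$.

(i) The generators $L_{1}f=f''+f'$ and $L_2f=f''-f'$ commute, but they are not symmetric with respect to Lebesgue measure. The positive function $e^{-x/3}$ is annihilated by $2L_1+L_2$.

(ii) The generators $L_{1,2}f=\bigl((1\pm\frac12\sin x)f'\bigr)'$ are symmetric, but they do not commute. We have
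\[
(2+\cos x)L_1f+(2-\cos x)L_2f=(4+\sin x\cos x)f''+(\cos^2x)f' .
\]
This operator annihilates the positive, exponentially decreasing function
\[
x\mapsto\int_x^\infty\exp\Bigl(-\int_0^y\frac{\cos^2v}{4+\sin v\cos v}\,dv\Bigr)dy .
\]

In both cases the conclusions of Corollary \ref{cor:elliptic} fail.
\end{Rem}

\appendix
\section{A two-point inequality}\label{app}

We use the notation $\eps$, $p$, $\Gamma$, $\Psi$ of Section \ref{sec:occ}.

\begin{Lem}\label{lem:two-point}
Inequality \eqref{eq:two-point} holds for all $m,m'\in\Gamma$ and $i\in\{1,\dots,k\}$.
\end{Lem}
\begin{proof}
Write $m=(u,ua)$ and $m'=(v,vb)$ with $a,b\in[1,\Lambda]^k$. By symmetry and continuity we may assume that $u\ge v>0$. Put $R=\sqrt k\,\Lambda$, so that $|a|,|b|\le R$ and $8R^2\eps\le1$. Let
\[
E=(u-v)(u^\eps-v^\eps),\qquad W=u^\eps v+uv^\eps,\qquad\zeta=\eps v^\eps(u-v).
\]
By concavity,
\[
\eps u^{\eps-1}(u-v)\le u^\eps-v^\eps\le\eps v^{\eps-1}(u-v).
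\]
Since $W\ge uv^\eps$, it follows that
\begin{equation}\label{eq:zeta}
v(u^\eps-v^\eps)\le\zeta,\qquad\frac{\zeta^2}W\le\eps^2u^{\eps-1}(u-v)^2\le\eps E .
\end{equation}

Let $G(m)=m_0^{p-2}\sum_{j\ge1}m_j^2$ and $D=(\nabla G(m)-\nabla G(m'))\cdot(m-m')$. The left side of \eqref{eq:two-point} equals $pE-3\eps D$. We have
\[
\nabla G(m)\cdot m=p\,u^p|a|^2,\qquad\nabla G(m)\cdot m'=u^\eps v\bigl(\eps|a|^2+|b|^2-|a-b|^2\bigr),
\]
and the same formulas hold with $m$ and $m'$ interchanged. Therefore
\[
D=\lambda|a|^2-\lambda'|b|^2+W|a-b|^2,
\]
where
\[
\lambda=\eps u^\eps(u-v)+u(u^\eps-v^\eps),\qquad\lambda'=\eps v^\eps(u-v)+v(u^\eps-v^\eps).
\]
Now $0\le\lambda'\le\lambda$, and $\lambda'\le2\zeta$ by \eqref{eq:zeta}. Also $\bigl||a|^2-|b|^2\bigr|\le2R|a-b|$. Hence
\begin{equation}\label{eq:D}
D\ge W|a-b|^2-4R\zeta|a-b|\ge\tfrac12W|a-b|^2-\frac{8R^2\zeta^2}W\ge\tfrac12W|a-b|^2-E .
\end{equation}

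On the other hand, $a_i\ge1$, and so by \eqref{eq:zeta} and \eqref{eq:D},
\begin{align*}
(ua_i-vb_i)(u^\eps-v^\eps)&=a_iE+v(u^\eps-v^\eps)(a_i-b_i)\\
&\ge E-\sqrt{\eps EW}\,|a-b|\\
&\ge\tfrac12E-\tfrac\eps2W|a-b|^2\ \ge\ \bigl(\tfrac12-\eps\bigr)E-\eps D .
\end{align*}
Since $\eps\le\frac18$, we have $3(\frac12-\eps)\ge\frac98\ge p$. Multiplying the last inequality by $3$ gives \eqref{eq:two-point}.
\end{proof}

\end{document}
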